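\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{eg}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\FA}{FA}
\DeclareMathOperator{\CAT}{CAT}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\gd}{\underline{\mathrm{gd}}}

\title{CAT(0) quotients of Coxeter groups and property $\FA_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Coxeter group with an infinite special subgroup of rank at most $n+1$ has an infinite quotient that acts properly and cocompactly on a locally finite $\CAT(0)$ complex of dimension at most $n$. This is a strong converse to Barnhill's criterion for property $\FA_n$, and the dimension is optimal. We also find the optimal dimension for $\CAT(-1)$ complexes, and we determine which subgroups have finite image in all such quotients. As part of the proof, we show that enlarging non-obtuse dihedral angles preserves the $\CAT(1)$ condition.
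\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a \emph{Coxeter system}, so that $S$ is finite and
\[W=\langle S\mid (st)^{m_{st}}=1\rangle,\]
with $m_{ss}=1$ and $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for $s\ne t$. A subset $T\subset S$ generates a \emph{special subgroup} $W_T$ of \emph{rank} $|T|$. Our $\CAT(0)$ \emph{complexes} are polyhedral, of piecewise constant curvature, and have finitely many isometry types of cells. Groups act on them by cellular isometries, and an action is \emph{geometric} if it is proper and cocompact.

Following Farb \cite{Farb}, we say that a group has \emph{property $\FA_n$} if it fixes a point whenever it acts on a $\CAT(0)$ complex of dimension at most $n$. For $n=1$ this is Serre's property FA. The earlier results closest to ours are these.
\begin{enumerate}
\item (Serre \cite{Serre}; see also Mihalik--Tschantz \cite{MT}) The group $W$ has FA exactly when no $m_{st}$ is infinite.
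\item (Barnhill \cite[Theorem 1.1]{Barnhill}) The group $W$ has $\FA_n$ provided that it has no infinite special subgroup of rank at most $n+1$.
\item Barnhill conjectured the converse. If $v+1$ is the least rank of an infinite special subgroup, she expressed $W$ as the colimit of a $v$--simplex of special subgroups, and her $\CAT(0)$ Conjecture asserts that the development is $\CAT(0)$. She proved this for $v=2$, and recorded Caprace's observation that it holds for $v\geq 9$.
\item (Duszenko \cite{Duszenko}) Minimal non-affine Coxeter groups have infinite word-hyperbolic quotients.
\end{enumerate}

The local groups in (3) are usually infinite, and the development is usually not locally finite. So the conjecture leaves open, even in dimension 2, whether $W$ can act without a fixed point on a locally finite complex, and whether it can do so with discrete image. We show that both can be achieved at no cost in dimension.

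\begin{theorem}\label{quotient}
Suppose $W_T$ is infinite and irreducible, of rank $n+1$. Then $W$ surjects onto a virtually torsion-free group that acts geometrically on a locally finite, piecewise Euclidean $\CAT(0)$ complex of dimension $n$. The action has a simplex as strict fundamental domain, and $W_T$ fixes no point. If $W_T$ is not affine, the complex can instead be taken piecewise hyperbolic and $\CAT(-1)$.
\end{theorem}

This gives the following strengthening of Barnhill's conjecture.

\begin{theorem}\label{cat0}
For $n\geq 1$ the following are equivalent:
\begin{enumerate}
\item[(i)] $W_T$ is finite whenever $|T|\leq n+1$.
\item[(ii)] $W$ has property $\FA_n$.
\item[(iii)] $W$ fixes a point whenever it acts on a locally finite $\CAT(0)$ complex of dimension at most $n$.
\item[(iv)] No infinite quotient of $W$ acts geometrically on a complex as in (iii).
\end{enumerate}
\end{theorem}

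In negative curvature the hypothesis of (2) can be weakened, and again we obtain an exact answer.

\begin{theorem}\label{catminus}
For $n\geq 1$ the following are equivalent:
\begin{enumerate}
\item[(i)] Every $m_{st}$ is finite, and every irreducible special subgroup of rank at most $n+1$ is finite or affine.
\item[(ii)] $W$ fixes a point whenever it acts on a $\CAT(-1)$ complex of dimension at most $n$.
\item[(iii)] No infinite quotient of $W$ acts geometrically on a locally finite $\CAT(-1)$ complex of dimension at most $n$.
\end{enumerate}
\end{theorem}

One can interpolate between these statements by bounding the dimension of flats, and one can treat all subgroups of $W$ at once. Let $1\leq r\leq n$. An \emph{$(n,r)$--complex} is a $\CAT(0)$ complex of dimension at most $n$ that contains no isometric copy of $\EE^{r+1}$. Call $P\subset S$ \emph{$(n,r)$--small} if every infinite irreducible special subgroup of $W_P$ of rank at most $n+1$ is affine of rank at least $r+2$.

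\begin{theorem}\label{general}
For any subgroup $H$ of $W$ the following are equivalent:
\begin{enumerate}
\item[(i)] $H$ is conjugate into $W_P$ for some $(n,r)$--small set $P$.
\item[(ii)] $H$ fixes a point whenever $W$ acts on an $(n,r)$--complex.
\item[(iii)] $H$ has finite image in every quotient of $W$ that acts geometrically on a locally finite $(n,r)$--complex.
\end{enumerate}
\end{theorem}

The proof has two parts. The first is Theorem \ref{monotone}: a complex modelled on one non-obtuse simplex remains $\CAT(1)$ when the dihedral angles of the simplex are enlarged. We prove it by combining a first variation formula with Bowditch's idea of shrinking short loops \cite{Bowditch}. Related curvature questions for branched covers were studied by Charney and Davis \cite{CD}. Curvature of typed complexes is also the subject of the recent preprint \cite{Shape}; we do not use its results and have not compared them in detail with Theorem \ref{monotone}.

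The second part replaces the special subgroups by finite quotients, in order of increasing rank. Alternating colimits with finite quotients is the method of Januszkiewicz and \'Swi\c{a}tkowski \cite{JS1,JS2}, and iterated fillings of a similar kind appear in \cite{BHMS}. The difficulty is to keep the intermediate hyperbolic groups residually finite. We carry a system of walls through the induction, so that the theorems of Agol \cite{Agol} and Haglund--Wise \cite{HW} apply at each stage. The use of mod $2$ covers to create walls in finite quotients comes from Wise's cubical small cancellation theory \cite{Wise}. Walls with more than two sides were used for cubulation by Lafont and Ruffoni \cite{LR}.

Sections 2--4 contain background, Theorem \ref{monotone}, and the splittings we need. The finite quotients are built in Section 5. The theorems above are proved in Section 6, and Section 7 gives an application to classifying spaces.

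\section{Coxeter groups}

A reference for this section is Davis \cite{Davis}.

\subsection{Definitions}
Let $B$ be the matrix with entries $B_{st}=-\cos(\pi/m_{st})$. For any matrix $G$, we write $G_J$ for the principal submatrix indexed by $J$. A subset $J\subset S$ is \emph{irreducible} if its Coxeter diagram is connected. It is \emph{spherical} if $W_J$ is finite, or equivalently if $B_J$ is positive definite. An irreducible $J$ is \emph{affine} if $B_J$ is positive semidefinite and singular. In that case $W_J$ is generated by the reflections in the facets of a Euclidean simplex. Its translations form a finite index subgroup $\Lambda\cong\ZZ^{|J|-1}$, and $W_J$ acts irreducibly on $\Lambda\otimes\RR$.

Each reflection of $W_J$ divides $W_J$ into two half-spaces. A nonempty intersection of a family of half-spaces is called \emph{convex}. Convex sets are connected in the Cayley graph, and every finite set lies in a finite convex set. A convex set in a product is a product of convex sets. If $C\subset W_J$ is convex, $c\in C$ and $I\subset J$, then $c^{-1}C\cap W_I$ is convex in $W_I$.

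A \emph{parabolic} subgroup is a conjugate of a special subgroup. Every subset of $W$ lies in a smallest parabolic subgroup, its \emph{parabolic closure}.

\begin{theorem}[{Caprace--Marquis \cite[Corollary H]{CM}}]\label{closure}
Every subgroup $H$ of $W$ contains an element whose parabolic closure has finite index in that of $H$.
\end{theorem}

\subsection{Gram matrices}
For a finite set $J$, let $\Delta_J$ be the simplex of rays in the orthant $\RR^J_{\geq0}$. For $I\subsetneq J$, its face of \emph{cotype} $I$ is given by $x_s=0$ for $s\in I$.

A \emph{Gram matrix} on $J$ is a symmetric matrix with diagonal entries $1$ and all other entries nonpositive. It is \emph{spherical} if it is positive definite. It is \emph{Euclidean} (resp.\ \emph{hyperbolic}) if its proper principal submatrices are positive definite and its determinant is zero (resp.\ negative). A matrix $G$ of one of these kinds is the matrix of inner products of the inward unit normals $e_s$ of a compact simplex in the corresponding geometry \cite[Section 6.8]{Davis}. It thus gives a metric on $\Delta_J$, in which the link of the face of cotype $I$ is $\Delta_I$ with the metric given by $G_I$. In the spherical case we identify the simplex with $\Delta_J$ by the coordinates $x_s=\langle v,e_s\rangle$.

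Inequalities between matrices or vectors are meant entrywise. A Gram matrix $G$ on $J\subset S$ is \emph{admissible} if $G\geq B_J$. This forces $G_{st}=0$ when $m_{st}=2$. The identity matrix is admissible.

\begin{lemma}\label{gram}
Let $G$ be a spherical Gram matrix on $J$.
\begin{enumerate}
\item[(i)] We have $G^{-1}\geq0$. In particular the simplex has diameter at most $\pi/2$.
\item[(ii)] Suppose $J\subset S$ is irreducible and not spherical, and $G$ is admissible. Then there is an admissible Euclidean matrix $A\leq G$. If $J$ is not affine, there is also an admissible hyperbolic matrix on $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $G=\mathrm{Id}-M$ with $M\geq0$. By the Perron--Frobenius theorem the spectral radius of $M$ is an eigenvalue, so it is less than $1$ and $G^{-1}=\sum M^k\geq0$. The entries of $G^{-1}$ are the inner products of vectors spanning the vertices, so (i) follows.

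For (ii), let $\lambda(t)$ be the least eigenvalue of $G(t)=(1-t)G+tB_J$. This is a concave function with $\lambda(0)>0\geq\lambda(1)$. Let $t_0$ be its first zero. The matrix $G(t_0)$ is indecomposable, so by Perron--Frobenius its proper principal submatrices are positive definite. Take $A=G(t_0)$. If $J$ is not affine, then $\lambda(1)<0$, and $G(t)$ is hyperbolic for $t$ slightly larger than $t_0$.
\end{proof}

\section{CAT(0) and CAT(1) complexes}

\subsection{Definitions and properties}
Piecewise spherical complexes are allowed to be disconnected, with distinct components at infinite distance. A subset is \emph{$\pi$--convex} if it contains every geodesic of length less than $\pi$ whose endpoints it contains. A \emph{closed geodesic} is an isometrically embedded circle. The \emph{link condition}, which holds in every $\CAT(\kappa)$ complex, says that the link of each cell is $\CAT(1)$. We use the following facts from Bridson and Haefliger \cite{BH} about complexes with finitely many isometry types of cells.

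\begin{enumerate}
\item[(F1)] A piecewise spherical complex is $\CAT(1)$ if and only if its Euclidean cone is $\CAT(0)$. A subcomplex is then $\pi$--convex if and only if its cone is convex. Hence spherical joins preserve both properties \cite[II.3.14, II.3.15]{BH}.
\item[(F2)] A geodesic segment is a finite concatenation of segments lying in cells. Let $z$ be an interior point of such a concatenation, in the open cell $\sigma$. The path is locally geodesic at $z$ in exactly two cases. Either it runs straight through $z$ within $\sigma$, or its two directions at $z$ have opposite components tangent to $\sigma$ and their normal components define points at distance at least $\pi$ in the link of $\sigma$ \cite[Chapter I.7]{BH}. In the second case we call $z$ a \emph{break point}.
\item[(F3)] Suppose a map from a connected complex to a $\CAT(0)$ complex sends cells isometrically to cells and embeds every link as a $\pi$--convex subcomplex. Then it is a local isometric embedding, and so it is an embedding with convex image \cite[II.4.14]{BH}.
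\item[(F4)] Let $X$ be connected and piecewise spherical, and satisfy the link condition. Let $\ell(X)\leq\pi$ be maximal such that points at distance less than $\ell(X)$ are joined by unique geodesics. Then $\ell(X)>0$. These geodesics vary continuously with their endpoints, local geodesics of length less than $\ell(X)$ are geodesics, and triangles of perimeter less than $2\ell(X)$ satisfy the $\CAT(1)$ inequality. The complex is $\CAT(1)$ if and only if $\ell(X)=\pi$. Otherwise it contains a closed geodesic of length $2\ell(X)$ \cite[I.7.52--I.7.58, II.4.9, II.5.4]{BH}.
\end{enumerate}

\subsection{Group actions}\label{actions}
A group with a bounded orbit in a $\CAT(0)$ complex fixes a point \cite[II.2.8]{BH}. Every cellular isometry is semisimple, that is, it fixes a point or translates a geodesic line \cite{Bridson}. It follows that a finitely generated abelian group of cellular isometries acts by translations on some invariant flat, possibly a point. Indeed, one passes to the minimal set of a generator, splits off the direction of its axes if it has any, and applies induction \cite[II.6.2, II.6.8, II.6.9]{BH}.

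We need one consequence of Helly's theorem.

\begin{prop}[{\cite{Farb}, \cite[Corollary 5.10]{Barnhill}}]\label{helly}
Consider finitely many cellular isometries of a $\CAT(0)$ complex of dimension at most $n$. If any $n+1$ or fewer of them have a common fixed point, then they all do.
\end{prop}

We also use Sageev's construction \cite{Sageev1,HrW}. Suppose a set $X$ has a family of partitions $\{U,X-U\}$, with any two points split by only finitely many of them. Two partitions \emph{cross} if all four intersections of their parts are nonempty. There is a \emph{dual} $\CAT(0)$ cube complex whose hyperplanes correspond to the partitions, and a natural map from $X$ to its vertex set. The hyperplanes between the images of $x$ and $y$ correspond to the partitions that split $x$ from $y$. When pairwise crossing families have bounded size, the maximal ones correspond to the maximal cubes. If no two partitions cross, the dual is a tree.

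\begin{theorem}[Agol \cite{Agol}, Haglund--Wise \cite{HW}]\label{special}
Let a word-hyperbolic group $\Gamma$ act geometrically on a $\CAT(0)$ cube complex $\Sigma$. Then quasiconvex subgroups of $\Gamma$ are separable. Moreover, $\Gamma$ has a torsion-free finite index subgroup, each of whose finite index subgroups $N$ has the following property. Let $\cA$ be the right-angled Artin group with a generator for each hyperplane of $N\backslash\Sigma$, two generators commuting when the hyperplanes cross. Then the natural map from $N\backslash\Sigma$ to the Salvetti complex of $\cA$ is a local isometry, and the image of $N$ in $\cA$ is separable.
\end{theorem}

Here \emph{separable} means closed in the profinite topology. Right-angled Artin groups are residually finite.

\subsection{Short homotopies}
The next lemma is a form of a principle of Bowditch \cite{Bowditch}. Since our complexes need not be locally compact, we give a proof, using Birkhoff's midpoint process.

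\begin{lemma}\label{birkhoff}
Let $X$ be as in (F4) and let $\lambda<\pi$. If two constant speed local geodesics $[0,1]\to X$ are homotopic rel endpoints through $\lambda$--Lipschitz paths, then they are equal.
\end{lemma}

\begin{proof}
Choose $\mu\in(\lambda,\pi)$ and an integer $k\geq2$ with $\delta=\mu/k<\ell(X)/2$. Write $m(\cdot,\cdot)$ for midpoints. On a ball of radius $\delta$ in the unit sphere, halving the distance to the center has Lipschitz constant $1/(2\cos(\delta/2))$. By comparison,
\begin{equation}\label{mid}
d(m(p,q),m(p,q'))\leq \frac{d(q,q')}{2\cos(\delta/2)}\qquad\text{if } d(p,q),\,d(p,q')\leq\delta .
\end{equation}
Let $\Omega$ be the space of sequences $x=(x_0,\dots,x_k)$ with the given endpoints and with $d(x_j,x_{j+1})\leq\lambda/k$. Put $x_{j+1/2}=m(x_j,x_{j+1})$. Define $Mx$ by keeping the endpoints and setting $(Mx)_j=m(x_{j-1/2},x_{j+1/2})$ for $0<j<k$. The triangle inequality gives $Mx\in\Omega$.

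Suppose $x,y\in\Omega$ satisfy $d(x_j,y_j)\leq a\sin(\pi j/k)$ for all integers $j$, where $a\leq(\mu-\lambda)/k$. Two applications of \eqref{mid} give the same bound at half-integers, with $a$ replaced by $\beta a$, where
\[\beta=\frac{\cos(\pi/2k)}{\cos(\mu/2k)}<1 .\]
Repeating this gives the bound for $Mx$ and $My$ with $\beta^2a$. So the equivalence relation defined by $d(M^ix,M^iy)\to0$ has open classes. Sampling the homotopy at the times $j/k$ gives a path in $\Omega$, whose ends are therefore equivalent. Both ends are fixed by $M$, so they are equal, and they determine the two local geodesics.
\end{proof}

\begin{cor}\label{stable}
Let $(X,d)$ be as in (F4), and let $d'$ be a metric on $X$ with $d\leq Kd'$. Suppose a closed geodesic of $d$ has $d'$--length $L$, with $KL<2\pi$. Then it is impossible that all pairs of points at $d'$--distance at most $L/2$ are joined by unique, continuously varying $d'$--geodesics.
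\end{cor}

\begin{proof}
Suppose they are, and cut the closed geodesic into two arcs of $d'$--length $L/2$. Replace longer and longer initial segments of each arc by $d'$--geodesics. This deforms both arcs to the same path through paths that are $(KL/2)$--Lipschitz for $d$. After reparametrizing the arcs at constant $d$--speed, which can be done through such paths, we contradict Lemma \ref{birkhoff}.
\end{proof}

\subsection{Enlarging the dihedral angles}
A \emph{$J$--complex} is a complex $X$ with a map to $\Delta_J$ that identifies each closed cell with a face. A spherical, Euclidean or hyperbolic matrix $G$ on $J$ turns $X$ into a metric complex $X_G$. The map to $\Delta_J$ is $1$--Lipschitz, so segments in cells are geodesics. The link of a cell of cotype $I$ is an $I$--complex with the metric given by $G_I$.

\begin{theorem}\label{monotone}
Let $X$ be a $J$--complex, and let $A\leq G$ be Gram matrices on $J$ with $G$ spherical. Suppose that $A$ is spherical and $X_A$ is $\CAT(1)$, or that $A$ is Euclidean and $X_A$ is $\CAT(0)$. Then $X_G$ is $\CAT(1)$. Moreover, a subcomplex that is $\pi$--convex (resp.\ convex) in $X_A$ is $\pi$--convex in $X_G$.
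\end{theorem}

\begin{proof}
We use induction on $|J|$, the case $|J|=1$ being trivial. For the first assertion we may assume $X$ is connected. Put $E=G-A\geq0$ and $G(t)=G-tE$. Let $t$ range over $[0,1]$ if $A$ is spherical and over $[0,1)$ otherwise. Then $G(t)$ is spherical and defines a metric $d_t$ on $X$, with length function $L_t$. By induction each $d_t$ satisfies the link condition. The bi-Lipschitz constant between $d_t$ and $d_\tau$ tends to $1$ as $\tau\to t$.

\medskip\noindent\textbf{Step 1.} \emph{If $\gamma$ is a closed geodesic of $d_t$, then $\frac{d}{d\tau}L_\tau(\gamma)\leq0$ at $\tau=t$.}

Project $\gamma$ to a closed unit speed path $v$ in the simplex of $G(t)$. Write $v=\sum c_se_s$, so that its coordinate vector is $x=G(t)c$. Primes denote derivatives along the path. With $q=G(\tau)^{-1}$ regarded as a bilinear form, the squared speed for $d_\tau$ is
\[\frac{q(x,x)\,q(x',x')-q(x,x')^2}{q(x,x)^2}.\]
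At $\tau=t$ we have $q(x,x)=q(x',x')=1$, $q(x,x')=0$ and $dq/d\tau=G(t)^{-1}EG(t)^{-1}$. So the $\tau$--derivative of the squared speed is $E(c',c')-E(c,c)$. Away from break points $c''=-c$, and this expression equals $(E(c,c'))'$. Integrating around the loop gives
\begin{equation}\label{variation}
\frac{d}{d\tau}\Big|_{\tau=t}L_\tau(\gamma)=-\frac12\sum_{\text{break points}}E(c,\,c'_+-c'_-).
\end{equation}
Lemma \ref{gram} gives $c=G(t)^{-1}x\geq0$. Consider a break point in an open cell of cotype $I$. By (F2), the jump $v'_+-v'_-$ is orthogonal to the linear span of that face, so it is a combination of the $e_s$ with $s\in I$. For $s\in I$ the nonnegative function $x_s$ vanishes at the break point, so $\langle v'_+-v'_-,e_s\rangle\geq0$. Since $G(t)_I^{-1}\geq0$, we get $c'_+-c'_-\geq0$. Hence \eqref{variation} is nonpositive.

\medskip\noindent\textbf{Step 2.} \emph{The complex $X_G$ is $\CAT(1)$.}

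Put $f(t)=2\ell(X,d_t)$, and suppose $f(0)+\varepsilon<2\pi$ for some $\varepsilon>0$. We claim that
\begin{equation}\label{systole}
f(t)\leq f(0)+\varepsilon t\quad\text{for all }t.
\end{equation}
Whenever $t$ satisfies this inequality, (F4) provides a closed geodesic $\gamma_t$ of $d_t$ of length $f(t)$. If the bi-Lipschitz constant $K$ between $d_t$ and $d_\tau$ has $K^2(f(0)+\varepsilon)<2\pi$, then Corollary \ref{stable} gives
\[f(\tau)\leq L_\tau(\gamma_t)\leq Kf(t).\]
It follows that the set of parameters satisfying the inequality is closed. By Step 1 we also have $L_\tau(\gamma_t)\leq f(t)+\varepsilon(\tau-t)$ for $\tau$ slightly larger than $t$, so the set contains such $\tau$. This proves \eqref{systole}.

If $A$ is spherical, \eqref{systole} contradicts $f(1)=2\pi$. Suppose $A$ is Euclidean. Its kernel is spanned by a vector $u$ with positive entries, and a suitable positive multiple of $G(t)^{-1}$ tends to $uu^{\mathsf T}$ as $t\to1$. So the edge lengths of the simplex of $G(t)$ tend to zero, while its dihedral angles tend to those given by $A$. It therefore has a face-preserving map onto a rescaled copy of the Euclidean simplex, with bi-Lipschitz constant tending to $1$. Applying this map in every cell, we find that $d_t$ is $K$--bi-Lipschitz to a $\CAT(0)$ metric, with $K\to1$ as $t\to1$. Together with \eqref{systole}, this contradicts Corollary \ref{stable}.

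\medskip\noindent\textbf{Step 3.} \emph{Convexity is preserved.}

Let $Y$ be a nonempty subcomplex as in the statement. The double $X\cup_YX$ is a $J$--complex. It satisfies our hypothesis by the gluing theorem \cite[II.11.1]{BH}, applied to cones in the spherical case. So it is $\CAT(1)$ for $G$. The fixed set $Y$ of the involution exchanging the two copies is then $\pi$--convex in the double. Folding is a $1$--Lipschitz retraction onto $X_G$, so $X_G$ is isometrically embedded in the double, and $Y$ is $\pi$--convex in $X_G$.
\end{proof}

\section{Group decompositions}

\subsection{Coset complexes}
For $J\subset S$, a \emph{$J$--group} is a quotient $Q$ of $W_J$ in which no element of $J$ becomes trivial. Write $Q_I$ for the image of $W_I$. A \emph{residue} of type $I$ is a coset $gQ_I$, viewed as a subgraph of the Cayley graph with edges labelled by $I$. It is \emph{proper} if $I\neq J$.

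Let $X(Q)$ be the $J$--complex obtained from $Q\times\Delta_J$ by identifying $(g,x)$ with $(g',x)$ when $x$ lies in the face of cotype $I$ and $g^{-1}g'\in Q_I$. Its cells of cotype $I$ correspond to the residues of type $I$, and their links are copies of $X(Q_I)$. In particular its top cells, or \emph{chambers}, correspond to elements of $Q$, and their facets correspond to edges of the Cayley graph. For $V\subset Q$, let $|V|$ be the union of the corresponding closed chambers.

\begin{theorem}[{\cite[II.12.28]{BH}}]\label{develop}
Consider a simple complex of groups over a Euclidean (resp.\ hyperbolic) simplex. If the links in its local developments are $\CAT(1)$, then the local groups inject into the colimit, and the development is $\CAT(0)$ (resp.\ $\CAT(-1)$).
\end{theorem}

\begin{prop}\label{coxcomplex}
For every admissible spherical matrix $G$ on $J\subset S$, the complex $X(W_J)_G$ is $\CAT(1)$.
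\end{prop}

\begin{proof}
Use induction on $|J|$. If $J$ is reducible, the complex is a spherical join and (F1) applies. If $J$ is spherical, put $A=B_J$, so that $X(W_J)_A$ is a round sphere. Otherwise choose a Euclidean $A\leq G$ by Lemma \ref{gram}. Then $W_J$ is the colimit of its proper special subgroups, so $X(W_J)_A$ is $\CAT(0)$ by induction and Theorem \ref{develop}. In the last two cases Theorem \ref{monotone} finishes the proof.
\end{proof}

\subsection{The splitting determined by $T$}\label{splitting}
Let $T\subset S$ be irreducible and not spherical, and put $T'=S-T$. Fix an admissible Euclidean or hyperbolic matrix $A$ on $T$, and let $G^0=A\oplus\mathrm{Id}_{T'}$. This matrix is admissible, and $G^0_J$ is spherical whenever $J\not\supset T$.

Given an $S$--group $Q$, assign the group $Q_{I\cup T'}$ to the face of $\Delta_T$ of cotype $I$. Let $\Gamma_T(Q)$ be the colimit of this simplex of groups, and let $Y_T(Q)$ be its development, with the metric given by $A$. Each Coxeter relation holds in some local group, because $m_{st}=\infty$ if $T=\{s,t\}$. So we have surjections $W\to\Gamma_T(Q)\to Q$.

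\begin{lemma}\label{split}
Suppose $X(Q_J)$ is $\CAT(1)$ for $G^0_J$ whenever $J\not\supset T$.
\begin{enumerate}
\item[(i)] The link of the face of cotype $I$ is a $\pi$--convex subcomplex of $X(Q_{I\cup T'})$.
\item[(ii)] The complex $Y_T(Q)$ is $\CAT(0)$, and it is $\CAT(-1)$ if $A$ is hyperbolic.
\item[(iii)] The group $W_T$ fixes no point of $Y_T(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The link consists of those cells of $X(Q_{I\cup T'})$ whose cotype contains $T'$. The cone on a chamber of $X(Q_{I\cup T'})$ is an orthogonal product of two cones, indexed by $I$ and $T'$. The projections to the first factor fit together to give a $1$--Lipschitz retraction onto the cone on the link. That cone is therefore convex. This proves (i), and (ii) follows from Theorem \ref{develop}.

For (iii), we first check that $t\notin Q_{T'}$ for $t\in T$. This is clear if $T'$ is empty. Otherwise, if $t\in Q_{T'}$, the chambers $1$ and $t$ of $X(Q_{T'\cup\{t\}})$ share a facet and the opposite vertex. This gives two geodesics of length at most $\pi/2$ with the same endpoints, which is impossible.

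So $t$ fixes a facet of the base simplex $\Delta_T$ but no interior point. If $W_T$ fixed a point $z$, the geodesic contraction of $\partial\Delta_T$ to $z$ would stay in the union of the fixed sets of the elements of $T$. Then $\partial\Delta_T$ would bound a chain that misses the interior of $\Delta_T$. This would give a nonzero top-dimensional cycle in the contractible complex $Y_T(Q)$.
\end{proof}

\begin{remark}\label{unfilled}
By Proposition \ref{coxcomplex}, the lemma applies to $Q=W$. Here $\Gamma_T(W)=W$, and the point stabilizers in $Y_T(W)$ are parabolic. When $T$ has least possible size and $A=B_T$, this is Barnhill's splitting \cite[Section 6.2]{Barnhill}, and (ii) is her $\CAT(0)$ Conjecture. Our aim is to satisfy the hypothesis of the lemma with $Q$ finite.
\end{remark}

\subsection{Walls}
\begin{defn}
A \emph{wall system} on a $J$--group $Q$ is a $Q$--invariant partition of the edges of its Cayley graph into sets called \emph{walls}. The \emph{sides} of a wall $h$ are the vertex sets of the components left after deleting the edges of $h$. The \emph{carrier} $|h|\subset X(Q)$ is the union of the closed facets corresponding to these edges. The \emph{blocks} of $h$ are $|h|$ and the sets $|V|$, for $V$ a side. We say that $h$ \emph{separates} two points of $X(Q)$ if none of its blocks contains both.
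\end{defn}

A wall may have more than two sides. All chambers containing a point outside $|h|$ lie in one side. So the components of $X(Q)-|h|$ are the sets $|V|-|h|$, which we call the \emph{open sides} of $h$. The frontier of such an open side is $|V|\cap|h|$.

\section{Finite quotients of special subgroups}

\subsection{The inductive statement}
Fix an admissible matrix $G^0$ on $S$ and a finite convex set $C^0\subset W$ containing $1$. Put
\[\cC_J=\{c^{-1}C^0\cap W_J : c\in C^0\}.\]
If $C\in\cC_J$, $c\in C$ and $I\subset J$, then $c^{-1}C\cap W_I\in\cC_I$.

We also choose finite sets $\cG_J$ of admissible matrices on $J$, in order of decreasing $|J|$. Start with $G^0_J$, the identity, and the restrictions to $J$ of the matrices chosen for sets properly containing $J$. If $J$ is affine, add $B_J$. If $J$ is irreducible but neither spherical nor affine, use Lemma \ref{gram} to add one hyperbolic matrix and, for each spherical member $G$, a Euclidean matrix $A\leq G$.

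\begin{prop}\label{main}
There are finite $J$--groups $Q_J$ with wall systems, one for each $J\subset S$, such that the following hold.
\begin{enumerate}
\item[(Q1)] For $I\subset J$, the inclusion $W_I\to W_J$ induces an injection $Q_I\to Q_J$. If a wall $h$ of $Q_J$ contains an edge of $Q_I$, then $h\cap Q_I$ is a wall of $Q_I$, and its sides are the nonempty intersections of $Q_I$ with the sides of $h$.
\item[(Q2)] For every spherical $G\in\cG_J$, the complex $X(Q_J)_G$ is $\CAT(1)$ and all blocks are $\pi$--convex.
\item[(Q3)] Any two points of $X(Q_J)$ lie in a common chamber or are separated by a wall.
\item[(Q4)] For $C\in\cC_J$, the map $X(W_J)\to X(Q_J)$ embeds $|C|$, and the image is $\pi$--convex for every spherical $G\in\cG_J$.
\end{enumerate}
\end{prop}

The proof is by induction on $|J|$ and occupies the rest of this section.

If $J$ is spherical, take $Q_J=W_J$ with its usual walls. For the metric $B_J$, carriers are great spheres, the other blocks are hemispheres, and $|C|$ is an intersection of hemispheres. So (Q2) and (Q4) follow from Theorem \ref{monotone}. Property (Q1) is standard. Property (Q3) holds because two points that are not strictly on opposite sides of any reflection hyperplane lie in a common chamber.

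If $J$ is reducible, let $Q_J$ be the product of the groups attached to its irreducible components. A wall is the product of a wall in one factor with all the other factors. For spherical $J$ this agrees with the previous definition. The complex $X(Q_J)$, its blocks and the sets $|C|$ are joins, so (Q1), (Q2) and (Q4) are inherited. If two points of the join lie in no common chamber, then in some factor their components are both defined and lie in no common chamber. This gives (Q3).

From now on $J$ is irreducible and not spherical.

\subsection{Walls in the colimit}
Let $\Gamma$ be the colimit of the groups $Q_I$ with $I\subsetneq J$. It is a quotient of $W_J$. By (Q2) and Theorem \ref{develop}, each $Q_I$ injects into $\Gamma$, and $X=X(\Gamma)$ is $\CAT(0)$ for every Euclidean or hyperbolic $A\in\cG_J$. The complex $X$ is locally finite and $\Gamma$ acts on it geometrically. If $J$ is affine, then $\Gamma=W_J$. Otherwise $X$ has a $\CAT(-1)$ metric, so $\Gamma$ is word-hyperbolic.

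Every proper residue of $\Gamma$ has a wall system, obtained by translation. Consider the equivalence relation on edges generated by lying in a common wall of a proper residue. Its classes form a wall system on $\Gamma$.

\begin{lemma}\label{convex}
Property (Q1) holds with $\Gamma$ in place of $Q_J$. For every Euclidean or hyperbolic $A\in\cG_J$, all blocks are convex in $X_A$, and each $|C|$ with $C\in\cC_J$ embeds in $X_A$ with convex image. Consequently (Q2) and (Q4) hold with $\Gamma$ in place of $Q_J$.
\end{lemma}

\begin{proof}
Consider triples $(R,k,V)$, where $R$ is a proper residue, $k$ is a wall of $R$, and $V$ is either all of $R$ or a side of $k$. Let $R'\supset R$ be a proper residue. By (Q1) there is a unique triple $(R',k',V')$ of the same kind with $k=k'\cap R$ and $V=V'\cap R$. Take a copy of the cell $R$ for each triple, and identify its face $R'$ with the copy indexed by $(R',k',V')$. This gives a complex $Z$ with a map to $X$.

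The link of $(R,k,V)$ maps isomorphically onto the subcomplex $|k|\cap|V|$ of the link of $R$. This is $\pi$--convex by (Q2). So by (F3), each component of $Z$ embeds in $X_A$ with convex image.

The components made of triples with $V=R$ correspond to the walls $h$ of $\Gamma$, and their images are the carriers. Thus $|h|$ is convex. Injectivity says that $h$ meets each proper residue in at most one wall of that residue.

Now take a triple $(R_0,k_0,V_0)$ with $V_0$ a side. Let $Z_0$ be its component, and let $h$ be the wall containing $k_0$. Define a mod $2$ cochain $\phi$ on the Cayley graph by setting $\phi(e)=1$ when the facet $e$ lies in the image of $Z_0$. It is supported on $h$. If a proper residue $R$ is not in the image of $Z_0$, then $\phi$ vanishes on $R$. Otherwise $Z_0$ contains exactly one triple $(R,k,V)$. The ends of an edge of $k$ lie in different sides, by (Q1) for residues of rank one, so on $R$ the cochain $\phi$ is the coboundary of the indicator function of $V$.

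Since $\Gamma$ is the colimit, loops in proper residues span the cycle space of its Cayley graph. So $\phi$ is the coboundary of a function on $\Gamma$. This function is constant on each side of $h$, and it distinguishes $V_0$ from the other sides of $k_0$. This proves (Q1).

Let $V$ be a side of $h$. The complex $|V|$ is connected. By (Q1), its link at a cell $R$ is either the whole link of $R$ or a block of $h\cap R$. So $|V|$ is convex by (F3). Likewise $|C|$ is connected, and its links have the form $|C'|$ with $C'\in\cC_I$ and $I\subsetneq J$. So (Q4) and (F3) apply to it. The last assertion now follows from Theorem \ref{monotone} and the choice of $\cG_J$.
\end{proof}

Let $d$ be the metric on $X$ given by $B_J$ if $J$ is affine, and by a hyperbolic member of $\cG_J$ otherwise. Rescale it so that chambers have diameter at most $1$. Let $\#(x,y)$ be the number of open sides, of all walls, that contain exactly one of $x$ and $y$. It is finite because the frontier of each such side meets the geodesic $[x,y]$.

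\begin{lemma}\label{proper}
Property (Q3) holds in $X$, and $d(x,y)\leq2\,\#(x,y)+1$ for all $x,y$.
\end{lemma}

\begin{proof}
Suppose $[x,y]$ has $j$ break points. They divide it into $j+1$ segments, each lying in a chamber. So $d(x,y)\leq j+1$, and $j\geq1$ unless $x$ and $y$ lie in a common chamber.

Let $z$ be a break point, in the open cell $R$. The two normal directions at $z$ are at distance at least $\pi$, so by Lemma \ref{gram} they lie in no common chamber of the link. By (Q3) a wall of $R$ separates them. Let $h$ be the wall of $\Gamma$ that contains it. By (Q1), no block of $h$ contains a neighborhood of $z$ in $[x,y]$. Since blocks are convex, $h$ separates $x$ from $y$, and $z$ is an endpoint of the interval $[x,y]\cap|h|$.

Each wall arises from at most two break points, so at least $j/2$ walls separate $x$ from $y$. Each of them has an open side containing exactly one of the two points.
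\end{proof}

\begin{lemma}\label{cross}
If two open sides $U,U'$ have disjoint frontiers, then the partitions $\{U,X-U\}$ and $\{U',X-U'\}$ do not cross.
\end{lemma}

\begin{proof}
Frontiers are nonempty and convex, hence connected. So one of $U$ and $X-U$ has closure disjoint from $\partial U'$; call it $O$. Define $O'$ symmetrically. Then $O\cap O'$ is a proper subset of $X$ with empty frontier, so it is empty.
\end{proof}

\subsection{A cocycle}
\begin{lemma}\label{cocycle}
There is a torsion-free normal subgroup $N_0$ of finite index in $\Gamma$ such that distinct walls in one $N_0$--orbit have disjoint carriers, and such that the following holds. There is a right-angled Artin group $\cA$, generated by the $N_0$--orbits $[U]$ of open sides, on which $\Gamma$ acts by $g[U]=[gU]$. There is a map $w\colon X\times X\to\cA$ such that:
\begin{enumerate}
\item[(i)] $w(x,y)w(y,z)=w(x,z)$, and $w(gx,gy)=g\cdot w(x,y)$ for $g\in\Gamma$.
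\item[(ii)] The element $w(x,y)$ has word length $\#(x,y)$. It is a product of letters $[U]^{\pm1}$, one for each open side $U$ containing exactly one of $x$ and $y$.
\item[(iii)] For each $x$, the subgroup $\cA_x=\{w(x,gx):g\in N_0\}$ is separable.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $J$ is affine. Each carrier is an open and closed subset of a reflection hyperplane, so the open sides are half-spaces. Let $N_0$ be the translation subgroup and let $\cA$ be free abelian. Put
\[w(x,y)=\sum_U\big(1_U(y)-1_U(x)\big)[U].\]
Translates of a half-space are nested, so no cancellation occurs. All subgroups of $\cA$ are separable.

Otherwise, let $\Sigma$ be the cube complex dual to the partitions $\{U,X-U\}$. The action of $\Gamma$ on $\Sigma$ is proper by Lemma \ref{proper}. It is cocompact by Sageev's argument \cite{Sageev2,HrW}. Indeed, by Lemma \ref{cross} a pairwise crossing family has pairwise intersecting convex frontiers. As $X$ is Gromov hyperbolic, these all meet a ball of uniformly bounded radius, so there are finitely many orbits of such families.

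The stabilizer of a wall $h$ is transitive on the edges of $h$ with a given label. It therefore acts cocompactly on the convex set $|h|$, so it is quasiconvex, and it is separable by Theorem \ref{special}. The elements $g$ with $g|h|\cap|h|\neq\emptyset$ form finitely many double cosets of this stabilizer, and there are finitely many orbits of walls. So we can choose a normal subgroup $N_0$ as in Theorem \ref{special} for which distinct walls in an orbit have disjoint carriers.

Label each edge of $\Sigma$ dual to $\{U,X-U\}$ by $[U]$, and orient it towards $U$. Let $w(x,y)$ be the element read along an edge path from the image of $x$ to the image of $y$. Then (i) is clear and (iii) is part of Theorem \ref{special}. A local isometry to the Salvetti complex sends combinatorial geodesics of $\Sigma$ to geodesic words, which gives (ii).
\end{proof}

Number the $N_0$--orbits of walls $1,\dots,p$, and say that the walls in the $i$th orbit, and their open sides, have \emph{color} $i$. Let $\rho_i$ be the endomorphism of $\cA$ that kills the generators of color $i$ and fixes the others. It does not increase word length, and $\rho_1\cdots\rho_p$ is trivial.

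Two open sides of color $i$ are disjoint or have disjoint frontiers, so their partitions do not cross. Let $\cT_i$ be the dual tree and $\theta_i$ the natural map from $X$ to its vertex set. The edges of $\cT_i$ are the open sides of color $i$. If $\theta_i(x)=\theta_i(y)$, then $\rho_i$ fixes $w(x,y)$.

The carrier of a wall $h$ of color $i$ is the full preimage of a vertex, which we also call $h$. By considering points near a frontier, we see that each open side of $h$ joins the vertex $h$ to a vertex that is not a wall. Also, $\theta_i$ changes by one edge at a time along $[x,y]$. So every vertex on the path from $\theta_i(x)$ to $\theta_i(y)$ is the image of a point of $[x,y]$.

\subsection{Construction of $Q_J$}
Let $b$ be the maximum of $\#(x,y)$ over pairs of points in a common chamber, and let $F\subset\cA$ be the ball of radius $4bp$. Choose $D_0\geq8bp+1$ large enough to bound the $d$--diameter of each $|C|$ with $C\in\cC_J$, and of each path that has length at most $2\pi$ for some spherical $G\in\cG_J$. Put $D=2D_0+2$.

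The coset $\cA_xw(x,y)=\{w(x,gy):g\in N_0\}$ depends only on the $N_0$--orbits of the open cells containing $x$ and $y$. So there are finitely many such cosets, and each is closed in the profinite topology. Hence $\cA$ has a finite index subgroup $K$ with the following properties.
\begin{enumerate}
\item[(K1)] If $d(x,y)\leq D$, then $K$ has no nontrivial element of length at most $2\,\#(x,y)$.
\item[(K2)] For all $x,y$, every element of $F\cap K\cA_xw(x,y)$ lies in $\cA_xw(x,y)$.
\end{enumerate}
Replacing $K$ by the intersection of all subgroups of at most its index, we may assume that every endomorphism of $\cA$ maps $K$ into itself. We write $\equiv$ for congruence modulo $K$. Put
\[N_1=\{g\in N_0: w(x,gx)\in K\}.\]
By Lemma \ref{cocycle}(i), this does not depend on $x$ and is a finite index normal subgroup of $\Gamma$. For $g\in N_1$ we have $w(x,gy)\equiv w(x,y)$.

\begin{lemma}\label{local}
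Suppose $d(x,y)\leq D$ and $g\in N_1$. If $y=gx$, then $g=1$. If $\theta_i(x)=\theta_i(gy)$, then $\theta_i(x)=\theta_i(y)$.
\end{lemma}

\begin{proof}
In the first case (K1) gives $\#(x,gx)=0$. Then $\langle g\rangle$ has a bounded orbit by Lemma \ref{proper}, so $g$ has finite order and is trivial.

In the second case $w(x,y)$ is congruent to an element fixed by $\rho_i$, so $w(x,y)\equiv\rho_iw(x,y)$. By (K1) these two elements are equal. Comparing word lengths shows that no open side of color $i$ contains exactly one of $x$ and $y$.
\end{proof}

Let $\Theta_i$ be the finite graph obtained from $N_1\backslash\cT_i$ by merging edges that have the same endpoints. It has no loops or multiple edges, and each edge has exactly one endpoint of the form $[h]$ with $h$ a wall. Let $\epsilon_i(x,y)$ be the mod $2$ chain in $\Theta_i$ given by the path from $\theta_i(x)$ to $\theta_i(y)$. Then
\[\epsilon_i(x,y)+\epsilon_i(y,z)=\epsilon_i(x,z),\qquad \partial\epsilon_i(x,y)=[\theta_i(x)]+[\theta_i(y)].\]
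Each $\epsilon_i$ is $N_1$--invariant. So $g\mapsto\epsilon_i(x,gx)$ is a homomorphism on $N_1$ that does not depend on $x$. Let $N_2$ be the intersection of the kernels of these homomorphisms. It has finite index, and it is normal in $\Gamma$ because $\Gamma$ permutes the graphs $\Theta_i$ compatibly with the maps $\epsilon_i$. We define
\[Q_J=\Gamma/N_2 .\]
The projection $X\to X(Q_J)$, written $x\mapsto\bar x$, is a covering. For a wall $h$ of $\Gamma$, let $\bar h$ be the image of the union of the walls in the orbit $N_1h$. The sets $\bar h$ form our wall system on $Q_J$.

\begin{lemma}\label{sides}
Let $h$ have color $i$, and suppose $\bar x$ and $\bar y$ lie in the same open side of $\bar h$. Then $\epsilon_i(x,y)$ contains no edge at $[h]$. If also $d(x,y)\leq D$, then $x$ and $y$ lie in the same open side of $h$.
\end{lemma}

\begin{proof}
A path in the open side lifts to a path from $x$ to $gy$, with $g\in N_2$, that misses the carriers of all walls in $N_1h$. Since $\epsilon_i(x,y)=\epsilon_i(x,gy)$, the first claim follows. If $d(x,y)\leq D$, then by Lemma \ref{local} the path from $\theta_i(x)$ to $\theta_i(y)$ embeds in $\Theta_i$. No edges cancel, so this path contains no open side of $h$.
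\end{proof}

\subsection{Proof of Proposition \ref{main}}
It remains to check the four properties for $Q_J$.

\medskip\noindent\textbf{Property (Q1).}
The finite groups $Q_I$ inject because $N_2$ is torsion-free. A proper residue meets at most one wall in $N_1h$, since their carriers are disjoint. If two of its chambers map to the same side of $\bar h$, then they lie in the same side of $h$ by Lemma \ref{sides}. So (Q1) follows from Lemma \ref{convex}.

\medskip\noindent\textbf{Properties (Q2) and (Q4).}
Fix a spherical $G\in\cG_J$. The complex $X(Q_J)_G$ satisfies the link condition. By Lemma \ref{local}, a closed geodesic of length less than $2\pi$ would lift to a closed local geodesic of the same length in the $\CAT(1)$ space $X_G$, which is impossible. So $X(Q_J)_G$ is $\CAT(1)$.

Let $\bar\gamma$ be a geodesic of length less than $\pi$, and let $\gamma$ be a lift, from $x$ to $y$. If the ends of $\bar\gamma$ lie in the image of $|C|$, we may assume $x\in|C|$ and $y\in g|C|$ with $g\in N_2$. Lemma \ref{local} gives $g=1$, so $\gamma\subset|C|$ by Lemma \ref{convex}. Lemma \ref{local} also shows that $|C|$ embeds. This proves (Q4).

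By Lemma \ref{local}, the path $\gamma$ meets the carrier of at most one wall in a given orbit $N_1h$. If it meets none, then $\bar\gamma$ lies in an open side of $\bar h$ and there is nothing to check. So suppose it meets $|h|$. If $\bar x,\bar y\in|\bar h|$, then $x,y\in|h|$, and so $\gamma\subset|h|$.

Suppose instead that $\bar x,\bar y\in|\bar V|$ for a side $\bar V$ of $\bar h$. Choose chambers at $x$ and $y$ that map into $\bar V$. By Lemma \ref{sides} they lie in one side $V$ of $h$, so $\gamma\subset|V|$. For $z\in\gamma$, the chambers of $V$ containing $z$ are connected within the residue of $z$ by edges outside $h$, by (Q1) for $\Gamma$. This residue meets no other wall in $N_1h$, so these chambers all map into one side of $\bar h$. That side is a locally constant function of $z$, so it is always $\bar V$. Hence $\bar\gamma\subset|\bar V|$, which proves (Q2).

\medskip\noindent\textbf{Property (Q3).}
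Suppose no wall of $Q_J$ separates $\bar x$ from $\bar y$. We first claim that for each color $i$ there are points $x_i$ and $y_i$, sharing chambers with $x$ and $y$ respectively, such that
\begin{equation}\label{zero}
\epsilon_i(x_i,y_i)=0 .
\end{equation}

Assume $\bar x,\bar y\in|\bar h|$ for some $h$ of color $i$. Then $\epsilon_i(x,y)$ is a cycle. For every other wall of $Q_J$ of that color, $\bar x$ and $\bar y$ are off the carrier and so lie in one open side. By Lemma \ref{sides} the cycle consists of edges at $[h]$. As $\Theta_i$ has no multiple edges, the cycle is zero, and we take $x_i=x$ and $y_i=y$.

Otherwise, for each wall $\bar h$ of color $i$ choose a side $V_{\bar h}$ with $\bar x,\bar y\in|V_{\bar h}|$. The point $x$ lies on at most one carrier $|h|$ of color $i$. If it lies on one, let $x_i$ be an interior point of a chamber at $x$ that maps into $V_{\bar h}$. If not, let $x_i=x$. Choose $y_i$ in the same way. Then $\bar x_i$ and $\bar y_i$ lie in all the chosen open sides, and Lemma \ref{sides} gives \eqref{zero}. This proves the claim.

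Next we move $y$ close to $x$. Taking the boundary of \eqref{zero} gives $g_i\in N_1$ with $\theta_i(x_i)=\theta_i(g_iy_i)$. So $z_i=w(x_i,g_iy_i)$ is fixed by $\rho_i$. Writing $u=w(x,y)$, we have $u\equiv a_iz_ia_i'$, where $a_i=w(x,x_i)$ and $a_i'=w(y_i,y)$ have length at most $b$. Since $\rho_i$ preserves congruences, we may apply it and eliminate $z_i$ to get
\[u\equiv a_i\rho_i(a_i)^{-1}\cdot\rho_i(u)\cdot\rho_i(a_i')^{-1}a_i' .\]
Apply $\rho_1\cdots\rho_{i-1}$ to the $i$th of these congruences, and substitute each result into the preceding one. As $\rho_1\cdots\rho_p(u)=1$, we find that $u\equiv f$ for some $f$ of length at most $4bp$. By (K2),
\[f=w(x,gx)\,u=w(x,gy)\quad\text{for some }g\in N_0 .\]
Then $w(x,gx)=fu^{-1}\in K$, so $g\in N_1$. Lemma \ref{proper} gives $d(x,gy)\leq D_0$.

In fact $g\in N_2$. The vertices $\theta_i(x_i)$ and $\theta_i(gy_i)$ lie in one $N_1$--orbit, and $d(x_i,gy_i)\leq D$. By Lemma \ref{local} they are equal, so $\epsilon_i(x_i,gy_i)=0$. With \eqref{zero} this gives $\epsilon_i(y_i,gy_i)=0$ for every $i$.

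Replacing $y$ by $gy$, we may therefore assume $d(x,y)\leq D_0$. Suppose a wall $h$ of $\Gamma$ separates $x$ from $y$. Then $|h|$ meets $[x,y]$. By assumption some block of $\bar h$ contains $\bar x$ and $\bar y$. If it is the carrier, Lemma \ref{local} shows that $x,y\in|h|$. If not, Lemma \ref{sides}, applied to interior points of chambers at $x$ and $y$, shows that $x,y\in|V|$ for a side $V$ of $h$. Both conclusions are contradictions. So $x$ and $y$ lie in a common chamber by Lemma \ref{proper}, and hence so do $\bar x$ and $\bar y$. This completes the induction. \qed

\section{Fixed points for Coxeter groups}

\subsection{Quotients of least dimension}
\begin{proof}[Proof of Theorem \ref{quotient}]
By Lemma \ref{gram} there is an admissible Euclidean matrix $A$ on $T$, and a hyperbolic one if $T$ is not affine. Apply Proposition \ref{main} with $G^0=A\oplus\mathrm{Id}$ and $C^0=\{1\}$. By (Q1) and (Q2), the finite group $Q=Q_S$ satisfies the hypothesis of Lemma \ref{split}. So $Y_T(Q)$ is an $n$--dimensional complex with the required curvature bound, and $W_T$ fixes no point of it.

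The local groups are finite, so $Y_T(Q)$ is locally finite and the quotient $\Gamma_T(Q)$ of $W$ acts on it geometrically. Every finite subgroup of $\Gamma_T(Q)$ is conjugate into a local group, and local groups inject into $Q$. Hence the kernel of $\Gamma_T(Q)\to Q$ is torsion-free.
\end{proof}

\begin{prop}\label{fixed}
If $P$ is $(n,r)$--small, then $W_P$ fixes a point whenever it acts on an $(n,r)$--complex.
\end{prop}

\begin{proof}
Let $T\subset P$ be affine with $|T|\geq r+2$, and let $\Lambda$ be the translation subgroup of $W_T$. By Section \ref{actions}, $\Lambda$ acts by translations on a flat, which has dimension at most $r$. So squared translation length extends to a positive semidefinite quadratic form on $\Lambda\otimes\RR$ of rank at most $r<|T|-1$. Its kernel is nonzero and $W_T$--invariant, so by irreducibility the form vanishes. Thus $\Lambda$ fixes a point, and so does $W_T$.

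Now let $I\subset P$ with $|I|\leq n+1$. Each irreducible factor of $W_I$ has bounded orbits, hence so does $W_I$. Apply Proposition \ref{helly}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{cat0} and \ref{catminus}]
Condition (i) says that $S$ is $(n,n)$--small in Theorem \ref{cat0}, and that it is $(n,1)$--small in Theorem \ref{catminus}. In both cases (i) implies (ii) by Proposition \ref{fixed}. From (ii) onward, each condition clearly implies the next.

If (i) fails in Theorem \ref{cat0}, there is an irreducible nonspherical $T$ with $|T|\leq n+1$, and Theorem \ref{quotient} shows that (iv) fails. If (i) fails in Theorem \ref{catminus}, we may further assume that $T$ is not affine or that $|T|=2$. The resulting complex is $\CAT(-1)$, being a tree in the second case.
\end{proof}

\begin{eg}
Let $W$ have type $E_k$ with $k\geq10$, so that its diagram is a simply laced tree with three arms of lengths $1$, $2$ and $k-4$. The only nonspherical connected subdiagram on at most nine vertices is the affine diagram $E_9$. So $W$ has $\FA_7$, and some infinite quotient of $W$ acts geometrically on an $8$--dimensional $\CAT(0)$ complex. Every action of $W$ on an $8$--dimensional $\CAT(-1)$ complex has a fixed point, while some infinite quotient acts geometrically on a $9$--dimensional one.
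\end{eg}

\subsection{Arbitrary subgroups}
Property (Q4) lets us preserve any given axis when we pass to a quotient. We use the notation of Section \ref{splitting}.

\begin{prop}\label{axis}
Suppose $g\in W$ fixes no point of $Y_T(W)$. Then there is a finite $S$--group $Q$ satisfying the hypothesis of Lemma \ref{split} such that $g$ has infinite order in $\Gamma_T(Q)$.
\end{prop}

\begin{proof}
The element $g$ translates a geodesic line $\gamma$, which has finitely many break points modulo $\langle g\rangle$. Move each of these into the base simplex by an element of $W$. Its normal directions become two points $u,u'$ at distance at least $\pi$ in the link of a face, say of cotype $I$. Put $J=I\cup T'$. By Lemma \ref{split}(i), their distance in $X(W_J)$ is also at least $\pi$.

Choose the finite convex set $C^0$ so that $u,u'\in|C^0\cap W_J|$ for each of these finitely many pairs. Let $Q=Q_S$ be given by Proposition \ref{main}. If the images of $u$ and $u'$ in $X(Q_J)$ were at distance less than $\pi$, then by (Q4) the geodesic between them would lift to $|C^0\cap W_J|$, which is impossible.

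By (F2), the natural equivariant map $Y_T(W)\to Y_T(Q)$ therefore sends $\gamma$ to a local geodesic. As $Y_T(Q)$ is $\CAT(0)$, the image is a geodesic line, and $g$ translates it nontrivially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Proposition \ref{fixed} shows that (i) implies (ii), and (ii) implies (iii) by properness. Suppose (i) fails. After conjugation, the parabolic closure of $H$ is a special subgroup $W_P$, and $P$ is not $(n,r)$--small. So $P$ contains an irreducible nonspherical set $T$ with $|T|\leq n+1$ such that either $T$ is not affine, or $T$ is affine and $|T|\leq r+1$. Take $A$ hyperbolic in the first case and $A=B_T$ in the second. Then every complex $Y_T(Q)$ given by Lemma \ref{split} is an $(n,r)$--complex.

Choose $g\in H$ as in Theorem \ref{closure}. If $g$ fixed a point of $Y_T(W)$, then so would its parabolic closure, by Remark \ref{unfilled}. Then $W_P$ would have a finite orbit and hence a fixed point, contrary to Lemma \ref{split}(iii). So Proposition \ref{axis} gives a finite $Q$ such that $H$ has infinite image in $\Gamma_T(Q)$. Thus (iii) fails.
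\end{proof}

\section{Classifying spaces for proper actions}

The dimensions we have obtained cannot be lowered even if the curvature condition is dropped. A \emph{classifying space for proper actions} of a group $\Gamma$ is a $\Gamma$--CW complex in which finite subgroups have contractible fixed sets and infinite subgroups have empty ones. Let $\gd(\Gamma)$ be the least dimension of such a space.

\begin{cor}
Let $W$ be an infinite Coxeter group.
\begin{enumerate}
\item[(i)] The minimum of $\gd(\Gamma)$ over the infinite quotients $\Gamma$ of $W$ equals the minimum of $|T|-1$ over the nonspherical sets $T\subset S$.
\item[(ii)] The minimum over the infinite word-hyperbolic quotients equals the minimum of $|T|-1$ over the irreducible nonspherical sets $T$ that are not affine of rank at least $3$.
\end{enumerate}
In (ii), the minimum of the empty set is $\infty$.
\end{cor}

\begin{proof}
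The complexes of Theorem \ref{quotient} are classifying spaces for proper actions, since fixed sets are convex. This gives the upper bounds.

Conversely, let $\Gamma$ be an infinite quotient with classifying space $Y$, and let $T$ be minimal such that $W_T$ has infinite image. Then $T$ is irreducible and not spherical. The fixed sets of the elements of $T$ have empty intersection, while every proper subfamily has contractible intersection. So their union has the homology of a sphere of dimension $|T|-2$. Since $Y$ is contractible, $\dim Y\geq|T|-1$.

Finally, if $T$ is affine, then by irreducibility its translation subgroup injects into $\Gamma$. When $\Gamma$ is word-hyperbolic, this forces $|T|=2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

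\bibitem{Barnhill} A. K. Barnhill, \emph{The $\FA_n$ Conjecture for Coxeter groups}, Algebr. Geom. Topol. 6 (2006), 2117--2150.

\bibitem{BHMS} J. Behrstock, M. Hagen, A. Martin and A. Sisto, \emph{A combinatorial take on hierarchical hyperbolicity and applications to quotients of mapping class groups}, J. Topol. 17 (2024).

\bibitem{Bowditch} B. H. Bowditch, \emph{Notes on locally CAT(1) spaces}, in: Geometric group theory (Columbus, OH, 1992), de Gruyter, 1995, 1--48.

\bibitem{Bridson} M. R. Bridson, \emph{On the semisimplicity of polyhedral isometries}, Proc. Amer. Math. Soc. 127 (1999), 2143--2146.

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CM} P.-E. Caprace and T. Marquis, \emph{Open subgroups of locally compact Kac--Moody groups}, Math. Z. 274 (2013), 291--313.

\bibitem{CD} R. Charney and M. Davis, \emph{Singular metrics of nonpositive curvature on branched covers of Riemannian manifolds}, Amer. J. Math. 115 (1993), 929--1009.

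\bibitem{Davis} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{Duszenko} K. Duszenko, \emph{Reflection length in non-affine Coxeter groups}, Bull. Lond. Math. Soc. 44 (2012), 571--577.

\bibitem{Farb} B. Farb, \emph{Group actions and Helly's theorem}, Adv. Math. 222 (2009), 1574--1588.

\bibitem{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem{HrW} G. C. Hruska and D. T. Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. 150 (2014), 453--506.

\bibitem{JS1} T. Januszkiewicz and J. \'Swi\c{a}tkowski, \emph{Hyperbolic Coxeter groups of large dimension}, Comment. Math. Helv. 78 (2003), 555--583.

\bibitem{JS2} T. Januszkiewicz and J. \'Swi\c{a}tkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006), 1--85.

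\bibitem{LR} J.-F. Lafont and L. Ruffoni, \emph{Special cubulation of strict hyperbolization}, arXiv:2206.03620.

\bibitem{MT} M. Mihalik and S. Tschantz, \emph{Visual decompositions of Coxeter groups}, Groups Geom. Dyn. 3 (2009), 173--198.

\bibitem{Sageev1} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995), 585--617.

\bibitem{Sageev2} M. Sageev, \emph{Codimension-1 subgroups and splittings of groups}, J. Algebra 189 (1997), 377--389.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Wise} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

\bibitem{Shape} \emph{Shape reduction, contractibility, and non-positive curvature for typed simplicial complexes}, preprint (2026), arXiv:2612.30155.

\end{thebibliography}

\end{document}
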